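\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\hX}{\widehat{X}^{o}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{On isolated singularities with solvable aspherical links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we classify in every dimension the normal isolated singularities whose link is aspherical with virtually solvable fundamental group. We show that they are exactly the cusps of products of complex balls of equal dimension, thereby extending a classical theorem on surfaces. Moreover, we deduce that all such singularities are log canonical. Finally, we describe up to finite index the fundamental group of any solvmanifold which is homotopy equivalent to a link.
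\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1972 Wagreich classified the normal surface singularities with solvable local fundamental group \cite{Wag}. Those with aspherical link are the cones over elliptic curves, the cusps of Hilbert modular surfaces, and their finite quotients, see also \cite{Neu}. Thus, for surfaces a purely topological condition recognizes the singularities at infinity of quotients of the ball and of the bidisc. It is natural to ask for the corresponding classification in higher dimensions. This includes the case of solvmanifolds in the general problem of deciding which manifolds are links, see Problem 1 in \cite{Kol}. The purpose of this paper is to give this classification.

Given positive integers $d$ and $e$, we realize the product of $d$ balls of dimension $e$ as the Siegel domain
\[
\mathcal{S}=\{(w,\zeta)\in\cc^{d}\times(\cc^{e-1})^{d}\ |\ y_{k}:=\im w_{k}-|\zeta_{k}|^{2}>0,\ k=1,\dots,d\},
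\]
and we set $\nu=y_{1}\cdots y_{d}$. Let $\Gamma$ be a group of affine automorphisms of $\mathcal{S}$ which preserves $\nu$ and acts freely, properly discontinuously and cocompactly on its level sets. A normal isolated singularity is a \emph{cusp of type $(d,e)$} if it has a punctured neighborhood biholomorphic to $\{\nu>t\}/\Gamma$ for some such $\Gamma$ and $t>0$, with the singular point at $\nu=\infty$. Our main result is the following.

\begin{theorem}\label{main}
Let $(X,x)$ be a normal isolated singularity of dimension $n\geq2$. Its link is aspherical with virtually solvable fundamental group if and only if $(X,x)$ is a cusp of type $(d,e)$ for some factorization $n=de$.
\end{theorem}

Theorem \ref{main} is somewhat surprising, because for $n\geq3$ the link usually says little about the singularity. A singular point may have a sphere as its link, and by a theorem of Kapovich and Koll\'ar every finitely presented group is the fundamental group of a link \cite{KK}. Moreover, the proofs for surfaces recover the resolution graph from the link, and this has no analogue in higher dimensions.

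The earlier results for $n\geq 3$ are of two kinds. First, Durfee and Hain found restrictions on the cohomology ring of an arbitrary link \cite{DH}, which exclude for example tori. Second, links of weighted homogeneous singularities are Sasakian. Following the work on K\"ahler nilmanifolds and solvmanifolds \cite{BG}, \cite{AN}, \cite{BC}, the Sasakian ones were determined in \cite{CDMY} and \cite{Kas}. The strongest statement in this direction is the following.

\begin{theorem}[De Nicola--Yudin \cite{DY}]
A compact aspherical Sasakian manifold with virtually solvable fundamental group is finitely covered by a Heisenberg nilmanifold.
\end{theorem}

This identifies the link in the presence of a $\cc^{*}$-action, and only the type $(1,n)$ appears. Theorem \ref{main} assumes no symmetry, it determines the analytic structure, and it exhibits one geometry for each divisor of $n$. As a first application, we obtain a strong restriction on the solvmanifolds that can occur as links.

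\begin{theorem}\label{groups}
Let $M$ be a closed aspherical manifold of dimension $2n-1\geq3$ with virtually solvable fundamental group. Assume that $M$ is homotopy equivalent to the link of a normal isolated singularity. Then there are a factorization $n=de$ and a finite index subgroup $\pi\leq\pi_{1}(M)$ with an exact sequence
\[
1\rightarrow N\rightarrow\pi\rightarrow\zz^{d-1}\rightarrow1,
\]
where $N$ is a lattice in the product of $d$ Heisenberg groups of dimension $2e-1$. Moreover, $\zz^{d-1}$ acts on the center of $N$ as a finite index subgroup of the units of a totally real field of degree $d$.
\end{theorem}

Here the Heisenberg group of dimension one is $\rr$. Note also that Theorem \ref{main} makes no assumption on the canonical divisor. It therefore gives a topological criterion for log canonicity.

\begin{proposition}\label{lc}
A singularity as in Theorem \ref{main} is $\qq$-Gorenstein and log canonical, and it is not log terminal.
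\end{proposition}

In prime dimension, and in particular for threefolds, the answer has the same form as for surfaces.

\begin{proposition}\label{prime}
If $n$ is prime, a singularity as in Theorem \ref{main} has a finite cover, unramified outside $x$, which is either a cone over an Abelian variety or a Hilbert modular cusp.
\end{proposition}

\begin{remark}
Every type with $de\geq2$ occurs in a Baily--Borel compactification. For $e=1$ take a Hilbert modular variety. For $e\geq2$ take the unitary group of a Hermitian form over a CM field of degree $2d$ with signature $(e,1)$ at all infinite places.
\end{remark}

Solvability cannot simply be omitted, as cones over products of curves show. Nevertheless, there are other cusps for which one may hope for a similar statement.

\begin{question}
Suppose the link of $(X,x)$ is homotopy equivalent to the link of one of the cusps of Tsuchihashi \cite{Tsu}. Is $(X,x)$ log canonical?
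\end{question}

Let us describe the contents of the paper. In Section \ref{preliminaries}, we fix notation and recall the Hodge theory of links. We also show that, after a finite cover, the kernel of the map from the local fundamental group to the fundamental group of the dual complex is nilpotent. In Section \ref{convexity}, we construct an Abelian variety from this kernel and we prove that the loops around the exceptional divisors span a simplicial cone. In Section \ref{uniformization}, we show that a certain logarithmic volume form has no zeros away from $x$, and we deduce Theorem \ref{main}. In Section \ref{applications}, we prove the remaining statements.

\section{Preliminaries, Notations and a Nilpotence Result}\label{preliminaries}

\subsection{Links, their covers and their dual complexes}

Let $X$ be a small contractible Stein representative of the germ, which we shrink when needed, and let $X^{o}=X\setminus\{x\}$. The germ is algebraic by \cite{Art}. By a \emph{resolution} we mean a projective morphism $f:Y\rightarrow X$ from a smooth $Y$, which is an isomorphism over $X^{o}$, such that:
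\begin{enumerate}
\item the reduced fiber $E=\sum E_{i}$ over $x$ is a simple normal crossing divisor, and every nonempty stratum $E_{I}=\bigcap_{i\in I}E_{i}$ is connected;
\item there is a divisor $\Phi=\sum\varphi_{i}E_{i}$, with all $\varphi_{i}>0$, such that $-\Phi$ is ample on $E$.
\end{enumerate}
Resolutions exist, and they can be chosen equivariant under a finite group acting on $X$. We will use the following form of the negativity lemma:
\begin{equation}\label{negativity}
\begin{minipage}{0.85\textwidth}
if $Z=\sum b_{i}E_{i}$ has a positive coefficient, then $-Z|_{E_{i}}$ is big for some $i$ with $b_{i}>0$.
\end{minipage}
\end{equation}
Indeed, if $t=b_{i}/\varphi_{i}$ is maximal, then $-Z=-t\Phi+(t\Phi-Z)$ restricts to an ample plus an effective divisor.

We identify the link, up to homotopy, with the boundary $L$ of the real oriented blow-up of $Y$ along the $E_{i}$. It comes with a map $\tau:L\rightarrow E$ whose fibers are tori, and we set $L_{i}=\tau^{-1}(E_{i})$ and $\pi=\pi_{1}(L)$. The \emph{meridian} of $E_{i}$ is a small positive loop around it. The meridians normally generate the kernel of $\pi\rightarrow\pi_{1}(E)$. By \eqref{negativity} the classes of the $E_{i}$ are independent in $H^{2}(Y,\qq)$, so the meridians have finite order in $H_{1}(L,\zz)$.

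Let $\Delta$ be the dual complex of $E$. Its \emph{cells} are the nonempty sets $I$ with $E_{I}\neq\emptyset$. There is an exact sequence
\[
1\rightarrow N\rightarrow\pi\rightarrow G:=\pi_{1}(\Delta)\rightarrow1,
\]
where $N$ is normally generated by the images of the groups $\pi_{1}(L_{i})$. It does not depend on the resolution, see \cite{KK} and \cite{Kol} for this material. We denote by $\hD$ the universal cover of $\Delta$, and by $\hE$, $\hY$, $\hL$, $\hX$ the induced $G$-covers. The strata of $\hE$ are projective, since they map isomorphically to those of $E$. We still write $E_{I}$ for them, with $I$ a cell of $\hD$, and we regard $\hE$ as a scheme locally of finite type.

A finite index subgroup of $\pi$ determines a finite cover of $X^{o}$, which is completed by one point to a normal isolated singularity. We call it simply a \emph{finite cover} of $X$. We use freely the basic properties of polycyclic groups, see \cite{Seg}. The next result is a local version of the fact that isolated characters with nonzero cohomology are torsion. For Galois theoretic arguments of this kind, see \cite{AN} and \cite{EK}.

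\begin{proposition}\label{nilpotent}
Assume that $L$ is aspherical and $\pi$ is virtually solvable. After replacing $X$ by a finite Galois cover, $\pi$ is polycyclic and $N$ is nilpotent.
\end{proposition}

\begin{proof}
Solvable Poincar\'e duality groups are polycyclic \cite{Bie}. Hence $\pi$ has a polycyclic subgroup $P$ of finite index whose commutator subgroup $P'$ is nilpotent. Let $\chi_{1},\dots,\chi_{s}$ be the nontrivial characters of $P$ occurring in $H_{1}(P',\cc)$. Their values are algebraic units. Since $P'$ is torsion free and $\bigcap\ker\chi_{k}$ acts unipotently on $H_{1}(P',\cc)$, the group $\bigcap\ker\chi_{k}$ is nilpotent. For a character $\chi\neq1$ we have $H^{1}(P,\chi)=\Hom_{P}(P',\chi)$. Thus $H^{1}(P,\chi_{k})\neq0$, and a polycyclic group has only finitely many characters with $H^{1}\neq0$.

Pass to a Galois cover for which $\pi\leq P$ and all $\chi_{k}(\pi)$ are torsion free. We still have $H^{1}(L,\chi_{k})\neq0$. Each $\chi_{k}$ now kills the meridians, so it is a character of $\pi_{1}(E)$. As its values are units, it defines a rank one $\ell$-adic local system on $E$.

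Choose an algebraic model of $Y$ over a finitely generated field $k_{0}$, and let $i$ and $j$ be the inclusions of $E$ and of its complement. The set of rank one local systems $\chi$ on $E_{\overline{k}_{0}}$ such that
\[
H^{1}(E_{\overline{k}_{0}},\chi\otimes i^{*}Rj_{*}\overline{\qq}_{\ell})=H^{1}(L,\chi)\neq0
\]
is finite and stable under the Galois group. After enlarging $k_{0}$, each $\chi_{k}$ is therefore Galois invariant. By Katz and Lang \cite{KL}, the Galois coinvariants of the abelianized geometric fundamental group of a smooth projective variety over $k_{0}$ are finite. So $\chi_{k}$ has finite order on each $\pi_{1}(E_{i})$, and is then trivial on it. It follows that $N\leq\bigcap\ker\chi_{k}$.
\end{proof}

From now on, we assume that $L$ is aspherical, $\pi$ is polycyclic and $N$ is nilpotent. These assumptions pass to finite covers.

\subsection{Hodge theory and vanishing theorems}\label{hodge}

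Let $V$ be a finite set of vertices spanning a connected subcomplex of $\hD$. Put $E_{V}=\bigcup_{i\in V}E_{i}$ and $L_{V}=\tau^{-1}(E_{V})$. The letter $V$ is reserved for these unions. Let $\mathcal{I}_{V}\subset\oo_{\hE}$ be the ideal of the union of the remaining components. Since $G$ is residually finite, a neighborhood of $E_{V}$ embeds in a resolution of a finite cover of $X$. Thus $L_{V}$ is the link of a projective subvariety of an algebraic variety, with a divisor removed. We use the following facts, for which we refer to \cite{DH}, \cite{Nav}, \cite{Mor} and \cite{PS}.

The cohomology of $L_{V}$ and the Malcev Lie algebra of $\pi_{1}(L_{V})$ carry real mixed Hodge structures. They are functorial in $V$ and compatible with cup products and brackets. The natural map from the cohomology of the Malcev Lie algebra to $H^{*}(L_{V})$ is a morphism of mixed Hodge structures. The Hodge filtration comes from the complexes $\Omega^{\bullet}_{Y}(\log E)|_{E_{I}}$, so that
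\[
F^{k+1}H^{k}(L_{V})=0,\qquad \mathrm{gr}^{0}_{F}H^{k}(L_{V})=H^{k}(E_{V},\oo).
\]
The group $H_{1}(L_{i})$ is an extension of $H_{1}(E_{i})$ by the span of the meridians in $L_i$, which has type $(-1,-1)$.

The same theory applies to the relative groups $H^{k}(\hL,\bigcup_{i\notin V}L_{i})$, whose direct limit is $H^{k}_{c}(\hL)$. We then have
\[
\mathrm{gr}^{0}_{F}H^{k}_{c}(\hL)=\varinjlim H^{k}(\mathcal{I}_{V})=:H^{k}_{c}(\hE,\oo).
\]
Classes coming from $H^{*}_{c}(\hD)$ have type $(0,0)$, and $H^{2n-1}_{c}(\hL)$ has type $(n,n)$.

For a unitary character $\rho$ of $\pi_{1}(\hE)$, the projection from the logarithmic de Rham complex gives a surjection
\begin{equation}\label{onto}
H^{k}_{c}(\hL,\rho)\rightarrow H^{k}_{c}(\hE,\oo\otimes\rho).
\end{equation}
In fact, the $\rho$-valued antiholomorphic forms on the strata are closed and stable under restriction, and their \v{C}ech complex computes the right hand side.

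Finally, we recall the relative Kawamata--Viehweg theorem, see \cite{KM}.

\begin{theorem}[Kawamata--Viehweg]\label{KV}
Let $a:Z\rightarrow A$ be a morphism of projective varieties with $Z$ smooth. Let $M$ be a divisor on $Z$, numerically equivalent to the sum of an $a$-ample $\rr$-divisor and of a simple normal crossing divisor with coefficients in $[0,1)$. Then $R^{q}a_{*}\omega_{Z}(M)=0$ for $q>0$.
\end{theorem}

In particular, this holds if $M$ is the reduced sum of the components with positive coefficient of an $a$-ample divisor $D$ with simple normal crossing support, because $M=\lceil\epsilon D\rceil$ for small $\epsilon>0$.

\begin{lemma}\label{GR}
Let $\mathbb{M}$ be the local system on $Y$ given by a finite dimensional complex representation of $G$. Then $H^{1}(Y,\omega_{Y}\otimes\mathbb{M})=0$.
\end{lemma}

\begin{proof}
Perturb the $\varphi_{i}$ to be linearly independent over $\qq$, and filter $\omega_{Y}$ by the sheaves $\omega_{Y}(-\lfloor t\Phi\rfloor)$, $t\geq0$. Each graded piece has the form $\omega_{E_{i}}(-\lfloor t\Phi\rfloor)$ with $t\varphi_{i}$ a positive integer. It has no higher cohomology by Theorem \ref{KV}, and $\mathbb{M}$ is trivial on $E_{i}$. The theorem on formal functions concludes the proof.
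\end{proof}

\section{Convexity of the meridians}\label{convexity}

In this section, we first determine the structure of $N$ and construct a map from $\hE$ to an Abelian variety. We then show that $\hE$ carries essentially one volume form, and we use this to locate the meridians.

\subsection{The Abelian variety}

Let $r$ be the Hirsch length of $G$.

\begin{proposition}\label{structure}
There are integers $g\geq0$ and $d\geq1$, with $n=g+d$ and $r=d-1$, and a central extension
\[
0\rightarrow U_{\zz}\rightarrow N\rightarrow\Lambda\rightarrow0,\qquad U_{\zz}\cong\zz^{d},\quad\Lambda\cong\zz^{2g},
\]
such that $U=U_{\zz}\otimes\rr$ is spanned by the commutators and by the meridians $m_{i}$ of the components of $\hE$. There are an Abelian variety $A$ with $H_{1}(A,\zz)=\Lambda$ and a morphism $\alpha:\hE\rightarrow A$ inducing $N\rightarrow\Lambda$. Moreover:
\begin{enumerate}
\item for $\ell\in U^{*}$, the class on $\hE$ of $D_{\ell}:=\sum\ell(m_{i})E_{i}$ is $\alpha^{*}c_{\ell}$, where $c_{\ell}\in H^{1,1}(A,\rr)$ is given, up to sign, by $\ell$ composed with the commutator pairing;
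\item cup product with a class $u\in H^{r}_{c}(\hD,\qq)$ gives isomorphisms $H^{q}(A,\oo)\cong H^{q+r}_{c}(\hE,\oo)$ for all $q$.
\end{enumerate}
If $\ell$ is integral, then (1) holds in integral cohomology.
\end{proposition}

\begin{proof}
The manifold $\hL$ is homotopy equivalent to the nilmanifold of $N$, which has dimension $2n-1-r$. Since $H^{p}(G,\qq G)$ is $\qq$ for $p=r$ and zero otherwise, the Hochschild--Serre spectral sequence shows that
\[
H^{r}(G,\qq G)\rightarrow H^{r}(\pi,\qq G)=H^{r}_{c}(\hL,\qq)
\]
is an isomorphism. This map factors through $H^{r}_{c}(\hD,\qq)$. We obtain a class $u$ of type $(0,0)$ which is Poincar\'e dual to the fundamental class of $N$. Hence cup product with $u$ is an isomorphism of mixed Hodge structures $H^{k}(\hL)\cong H^{k+r}_{c}(\hL)$. In particular, the top cohomology of $N$ has type $(n,n)$.

Let $\mathfrak{n}$ be the real Malcev Lie algebra of $N$. It is the direct limit of nilpotent truncations, of a fixed class, of the Malcev Lie algebras of the $L_{V}$. So it has a mixed Hodge structure, and Nomizu's isomorphism $H^{*}(\mathfrak{n})\cong H^{*}(\hL)$ respects it. As $\hD$ is simply connected, $H_{1}(\hL)$ is spanned by the images of the $H_{1}(L_{i})$. Therefore the types $(p,q)$ in the Deligne bigrading of $\mathfrak{n}^{*}_{\cc}$ satisfy $p,q\geq0$ and $p+q\geq1$.

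Choose a homogeneous basis of $\mathfrak{n}^{*}_{\cc}$. The sum of its first degrees is $n$. Let $\xi$ be the product of the basis elements with $p\geq1$, and let $k$ be their number. Every element of $\bigwedge\mathfrak{n}^{*}_{\cc}$ of first degree $n$ is a multiple of $\xi$, and multiplication by another basis element raises the second degree. Since the differential preserves the bigrading, $\xi$ is closed and not exact. Thus $F^{n}H^{k}(\hL)\neq0$, which forces $k\geq n$. It follows that $p\leq1$ for all basis elements, and by symmetry $q\leq1$.

The only types are then $(1,0)$, $(0,1)$ and $(1,1)$, say with multiplicities $g$, $g$ and $d$. We have $g+d=n$ and $2g+d=2n-1-r$, so $r=d-1$. The subspace $U=W_{-2}\mathfrak{n}$ is central, and by strictness it is spanned by brackets and meridians. It is thus rational, and we set $U_{\zz}=N\cap U$. The Hodge structure on $\Lambda\otimes\qq$ is a quotient of a finite sum of groups $H_{1}(E_{i},\qq)$, so it defines an Abelian variety $A$. A class in $H^{1,0}(A)$ gives a holomorphic $1$-form on each $E_{i}$. These forms agree on the intersections, and their integrals define $\alpha$.

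An integral $\ell$ pushes the extension out to the fundamental group of a circle bundle on $A$. Its Chern class $c_{\ell}$ has type $(1,1)$, since the bracket is a morphism of Hodge structures. The pull back of this bundle to $\hL$ has a section with winding number $\ell(m_{i})$ around $E_{i}$, which proves (1). Finally, $\mathrm{gr}^{0}_{F}H^{*}(\mathfrak{n})$ is the exterior algebra on the elements of type $(0,1)$, that is $H^{*}(A,\oo)$. Cup product with $u$ gives (2).
\end{proof}

The group $G$ acts linearly on $U$, with $m_{\gamma i}=\gamma m_{i}$. It also acts by affine maps on $A$, in such a way that $\alpha$ is equivariant.

The next argument adapts to our infinite cover the use of the Fourier--Mukai transform in the characterization of Abelian varieties, see \cite{Hac}. Recall that $\omega_{\hE}=\omega_{\hY}(\hE)|_{\hE}$.

\begin{proposition}\label{form}
There is a section $\Omega$ of $\omega_{\hE}$ such that, for every affine open set $A^{o}\subseteq A$, the $\oo(A^{o})$-module $H^{0}(\alpha^{-1}A^{o},\omega_{\hE})$ is freely generated by $\Omega$.
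\end{proposition}

\begin{proof}
Let $\mathcal{G}$ be the homotopy colimit of the perfect complexes $R\alpha_{*}\mathcal{I}_{V}$, along an exhaustion by sets $V$. The class $u$ gives a morphism $\oo_{A}[-r]\rightarrow\mathcal{G}$. We claim that its cone $\mathcal{H}$ is zero.

If $\rho\neq1$ is a unitary character of $\Lambda$, then $H^{*}(N,\rho)=0$ because $N$ is nilpotent. By Poincar\'e duality and \eqref{onto}, we get $H^{*}(A,\mathcal{G}\otimes\rho)=0$. Together with Proposition \ref{structure}(2), this shows that $H^{*}(A,\mathcal{H}\otimes P)=0$ for all $P\in\mathrm{Pic}^{0}(A)$. In other words, the Fourier--Mukai transform of $\mathcal{H}$ has zero derived fiber at every closed point.

On an affine chart $\mathrm{Spec}\,B$, this transform is a complex $M$ whose cohomology has countable dimension over $\cc$. Suppose $M\neq0$, and let $\mathfrak{p}$ be maximal among the primes with $M\otimes^{L}B/\mathfrak{p}\neq0$. Then $\mathfrak{p}$ is not a maximal ideal. For $b\notin\mathfrak{p}$ we have $M\otimes^{L}B/(\mathfrak{p},b)=0$, so $b$ acts invertibly on the cohomology of $M\otimes^{L}B/\mathfrak{p}$. This cohomology is then a nonzero vector space over the fraction field of $B/\mathfrak{p}$, which has uncountable dimension over $\cc$. Thus $M=0$, and $\mathcal{H}=0$ by Mukai's inversion formula \cite{Muk}.

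Perfect complexes are compact, so the inductive system $R\alpha_{*}\mathcal{I}_{V}$ is isomorphic, as an ind-object, to $\oo_{A}[-r]$. The $\omega_{\hE}$-dual of $\mathcal{I}_{V}$ is $\omega_{\hE}|_{E_{V}}$, and $r=\dim\hE-\dim A$. Grothendieck duality now gives, compatibly with restriction,
\[
H^{0}(\alpha^{-1}A^{o},\omega_{\hE})=\varprojlim\Hom(R\alpha_{*}\mathcal{I}_{V}|_{A^{o}},\oo_{A^{o}}[-r])=\oo(A^{o}).\qedhere
\]
\end{proof}

\subsection{Essential cells}

For a cell $J$ of $\hD$, let $\sigma_{J}$ and $W_{J}$ be the convex cone and the linear subspace of $U$ generated by the $m_{j}$, $j\in J$. Let $\iota(J)$ be the index of $\sum_{j\in J}\zz m_{j}$ in $U_{\zz}\cap W_{J}$. These indices are bounded, since there are finitely many $G$-orbits of cells. A \emph{neighbor} of $J$ is a vertex $j\notin J$ such that $J\cup j$ is a cell.

\begin{definition}
A cell is \emph{independent} if its meridians are linearly independent. An independent cell $I$ is \emph{essential} if $|I|=d$ and $\alpha(E_{I})=A$.
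\end{definition}

A \emph{weight} is a positive rational function $\varphi$ on the vertices of $\hD$, with finitely many values, such that $-\Phi=-\sum\varphi_{i}E_{i}$ is ample on every $E_{i}$. We do not require $G$-invariance, so a weight can be perturbed at a single vertex. By Proposition \ref{structure}(1),
\begin{equation}\label{ample}
D_{\ell}-t\Phi\ \text{ is $\alpha$-ample on every stratum, for all $\ell\in U^{*}$ and $t>0$.}
\end{equation}
Fix a weight. A rational $\ell\in U^{*}$ is \emph{adapted} to an independent cell $J$ if $\ell(m_{j})=\varphi_{j}$ for all $j\in J$. An essential cell $I$ has a unique adapted form $\ell_{I}$.

\begin{lemma}\label{existence}
Let $Z$ be either $\hY$, or the preimage in $\hY$ of a smooth hypersurface $R\subset Y$ such that $R+E$ has simple normal crossings. Let $y\neq0$ be a rational point of $\sigma_{Q}$, where $Z\cap E_{Q}\neq\emptyset$. Then $y\in\sigma_{J}$ for an independent cell $J$ such that $Z\cap E_{J}$ is nonempty and $\alpha$ is generically finite on each of its components.
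\end{lemma}

\begin{proof}
Let $\Sigma$ be the cone complex of formal sums $v=\sum a_{j}e_{j}$, with $a_{j}\geq0$, supported on cells whose stratum meets $Z$. Extend $m$ and $\varphi$ linearly to $\Sigma$. Given an independent cell $J$ of $\Sigma$ and an adapted $\ell$, put $\psi=\varphi-\ell\circ m$. Call $J$ \emph{minimal} if $\psi(v)\geq0$ for every $v$ in the star of $J$ with $m(v)\in W_{J}$. This does not depend on $\ell$.

In each cone, $m^{-1}(y)$ is a polyhedron on which $\varphi$ attains its minimum at a vertex. These vertices have independent supports, and their coordinates have bounded denominators. Hence $\varphi$ attains its minimum on all of $m^{-1}(y)$, at a point $v_{0}$ with independent support $J$. This cell is minimal. Indeed, given $v$ as above, write $m(v)=m(v')$ with $v'$ a real combination of the $e_{j}$, $j\in J$. Then $v_{0}+\epsilon(v-v')$ lies in $m^{-1}(y)$ for small $\epsilon>0$, so $\psi(v)=\varphi(v)-\varphi(v')\geq0$.

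Replace $J$ by a largest minimal cell containing it. Suppose that $\alpha$ has positive dimensional general fiber on a component of $Z\cap E_{J}$. By \eqref{ample}, the divisor $D_{\ell}-\Phi=-\sum\psi(e_{j})E_{j}$ is positive on a general curve in such a fiber. So $J$ has a neighbor $j$ in $\Sigma$ with $\psi(e_{j})<0$, and by minimality $m_{j}\notin W_{J}$.

Consider the points $v$ of the cone over the link of $J$ with $m(v)\equiv m_{j}$ modulo $W_{J}$. They form finitely many polyhedra, and $\psi\geq0$ on their recession cones. Thus $\psi$ attains its minimum at a point whose support $J_{1}$ is independent modulo $W_{J}$. Modify $\ell$ by a form vanishing on $W_{J}$ so that it becomes adapted to $J\cup J_{1}$. This changes $\psi$ by a constant on these polyhedra. The previous argument then shows that $J\cup J_{1}$ is minimal, a contradiction.
\end{proof}

Let $J$ be independent and let $\ell$ be adapted to it. We call a neighbor $j$ \emph{higher} if $\ell(m_{j})>\varphi_{j}$. Let $B_{J,\ell}$ be the divisor cut on $E_{J}$ by the higher neighbors, and set
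\[
\mathcal{F}_{J,\ell}=\alpha_{*}\omega_{E_{J}}(B_{J,\ell}).
\]
By adjunction, $\omega_{E_{J}}(B_{J,\ell})$ is a subsheaf of $\omega_{\hE}|_{E_{J}}$. The key result is the following lifting lemma.

\begin{lemma}\label{lifting}
Every section of $\mathcal{F}_{J,\ell}$ over an affine open set $A^{o}$ is the restriction to $E_{J}$ of a form $h\Omega$, with $h\in\oo(A^{o})$, which vanishes on all components $E_{i}$ with $\ell(m_{i})<\varphi_{i}$.
\end{lemma}

\begin{proof}
The numbers $\lambda_{i}=\ell(m_{i})/\varphi_{i}$ have bounded denominators. Let $E_{\geq t}$ and $E_{>t}$ be the sums of the components with $\lambda_{i}\geq t$ and $\lambda_{i}>t$, and put
\[
\mathcal{N}_{t}=\omega_{\hY}(E_{\geq t})/\omega_{\hY}(E_{>t}).
\]
Filter $\mathcal{N}_{t}$ by the number $p$ of poles along the components with $\lambda_{i}=t$. The $p$-th graded piece is the locally finite product of the sheaves $\omega_{E_{I}}(E_{>t})$, over the cells $I$ with $p$ vertices on which $\lambda=t$. The divisor $D_{\ell}-t\Phi$ has coefficient zero on such a cell, and its positive part has support $E_{>t}$. By \eqref{ample} and Theorem \ref{KV}, for $t>0$ these graded pieces have no higher cohomology on $\alpha^{-1}A^{o}$.

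The given section belongs to a graded piece of $\mathcal{N}_{1}$, so it lifts to $\mathcal{N}_{1}$. It then lifts successively to $\omega_{\hY}(E_{\geq1})/\omega_{\hY}(E_{>t})$, as $t$ runs through the discrete set of values of $\lambda$. Since $\hE$ is locally finite, these lifts define a section of $\omega_{\hY}(E_{\geq1})/\omega_{\hY}\subset\omega_{\hE}$. We conclude by Proposition \ref{form}.
\end{proof}

\begin{proposition}\label{essential}
Essential cells exist, and every rational point of a cone $\sigma_{Q}$ lies in the cone of an essential cell. Moreover, the following hold for every weight.
\begin{enumerate}
\item If $I$ is essential, then $\alpha:E_{I}\rightarrow A$ is birational, $\Omega|_{E_{I}}\neq0$, the divisor $B_{I,\ell_{I}}$ is $\alpha$-exceptional, and $-c_{\ell_{I}}$ is ample.
\item If $I$ is essential, $j\notin I$ and $\Omega|_{E_{j}}\neq0$, then $\ell_{I}(m_{j})>\varphi_{j}$.
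\item The cones of distinct essential cells have disjoint interiors.
\item If an independent cell $J$ is not contained in an essential cell, then $\mathcal{F}_{J,\ell}=0$ for every adapted $\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Some meridian is nonzero. Otherwise $\pi=\pi_{1}(E)$, and the identity of the aspherical manifold $L$ would factor up to homotopy through $E$, which has smaller dimension. Now apply Lemma \ref{existence} with $Z=\hY$. The resulting cell satisfies $n-|J|\leq g$ and $|J|\leq d$, so it is essential.

Let $I$ be essential. The rank of $\mathcal{F}_{I,\ell_{I}}$ is the degree of $\alpha|_{E_{I}}$, and it is at most one by Lemma \ref{lifting}. Let $\theta$ be the pull back to $E_{I}$ of a volume form of $A$. The lemma gives $\theta=h\Omega|_{E_{I}}$ over each affine open set. The functions $h$ glue, so $h$ is a nonzero constant. Hence $\mathcal{F}_{I,\ell_{I}}=\oo_{A}\theta$, and $B_{I,\ell_{I}}$ must be exceptional. Pushing forward to $A$ the equality
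\[
-\alpha^{*}c_{\ell_{I}}=-\Phi|_{E_{I}}+(\Phi-D_{\ell_{I}})|_{E_{I}},
\]
we see that $-c_{\ell_{I}}$ is the sum of a big and an effective class. On an Abelian variety such a class is ample. This proves (1).

Since $h$ is constant, Lemma \ref{lifting} also shows that $\ell_{I}(m_{j})\geq\varphi_{j}$ whenever $\Omega|_{E_{j}}\neq0$. If $j\notin I$, we can increase $\varphi_{j}$ slightly without changing $\ell_{I}$. This gives (2).

Finally, suppose $\mathcal{F}_{J,\ell}\neq0$. By Lemma \ref{lifting}, $\Omega$ is nonzero on $E_{j}$ for all $j\in J$. The same lemma gives $\ell(m_{i})\geq\varphi_{i}$ for every vertex $i$ of an essential cell, because $E_{i}$ dominates $A$ and $\Omega|_{E_{i}}\neq0$. Suppose that a point $y$ in the relative interior of $\sigma_{J}$ lies in the cone of an essential cell $I$, and write $y=\sum_{j\in J}a_{j}m_{j}=\sum_{i\in I}a'_{i}m_{i}$. Then
\[
\sum a_{j}\varphi_{j}=\ell(y)\geq\sum a'_{i}\varphi_{i}=\ell_{I}(y)\geq\sum a_{j}\varphi_{j}.
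\]
By (2), equality forces $J\subseteq I$. This proves both (3) and (4).
\end{proof}

\subsection{The cone}

Let $\mathcal{C}\subset U$ be the interior of the convex cone generated by all the meridians.

\begin{proposition}\label{cone}
All meridians lie in $\mathcal{C}$. The group $G$ acts faithfully on $U$, and it acts properly and cocompactly on $\mathcal{C}/\rr_{>0}$. Moreover:
\begin{enumerate}
\item $U_{\zz}\otimes\qq$ is a totally real field of degree $d$, on which a finite index subgroup $G_{0}\leq G$ acts as a finite index group of totally positive units;
\item $\mathcal{C}=\{\ell_{1}>0,\dots,\ell_{d}>0\}$, where the $\ell_{k}$ are the real embeddings up to sign;
\item $n=de$ for an integer $e$, and there are linear coordinates $(\zeta_{1},\dots,\zeta_{d})\in(\cc^{e-1})^{d}$ on $T_{0}A$ in which the Hermitian form of $-c_{\ell_{k}}$ is $|\zeta_{k}|^{2}$.
\end{enumerate}
\end{proposition}

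\begin{proof}
Fix an essential cell $I$. By Proposition \ref{essential}, $\ell_{I}$ is positive on every nonzero meridian. Perturbing $\varphi$ on $I$, the same holds for all nearby rational forms. Thus $\overline{\mathcal{C}}$ contains no line.

Suppose that some meridian is zero. As $\hD$ is connected, there is a vertex $j$ with $m_{j}=0$ having a neighbor with nonzero meridian. Then $D_{\ell_{I}}|_{E_{j}}$ is effective and nonzero, while its negative is nef. This is impossible.

Next, let $i$ be a vertex of an essential cell $I'$, and let $\ell\geq0$ on $\mathcal{C}$ with $\ell(m_{i})=0$. Then $D_{\ell}|_{E_{i}}$ is effective and numerically trivial on the fibers of $\alpha$, so none of its components dominates $A$. Hence $\ell$ vanishes on all meridians of $I'$, and $\ell=0$. So $m_{i}\in\mathcal{C}$. Every meridian lies in the cone of an essential cell, and therefore in $\mathcal{C}$.

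The action of $G$ on $U$ is faithful by Proposition \ref{essential}(3), since $G$ acts freely on cells. As a subgroup of $\mathrm{GL}(U_{\zz})$ preserving $\mathcal{C}$, it acts properly on $\mathcal{C}/\rr_{>0}\cong\rr^{d-1}$. Its Hirsch length is $d-1$, so the action is cocompact.

We claim that $G$ has no unipotent element $\gamma\neq1$. For a general rational $y\in\mathcal{C}$, the leading coefficient of the polynomial $k\mapsto\gamma^{k}y$ would be a nonzero rational vector $v\in\overline{\mathcal{C}}$ fixed by $\gamma$. By properness $v\in\partial\mathcal{C}$. The characteristic function of $\mathcal{C}$ is $G$-invariant, homogeneous of degree $-d$, and tends to infinity at the boundary. By cocompactness there are then $\gamma_{t}\in G$ with $\gamma_{t}(v+ty)\rightarrow0$ as $t\rightarrow0^{+}$. Since $\overline{\mathcal{C}}$ contains no line, $\gamma_{t}v\rightarrow0$. This contradicts the rationality of $v$.

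By the Lie--Kolchin theorem, $G$ therefore has a finite index subgroup $G_{0}\cong\zz^{d-1}$. It embeds in the units of the semisimple quotient of the $\qq$-algebra it generates. That quotient is a product of number fields of total degree at most $d$. By Dirichlet's theorem it must be a single totally real field of degree $d$. After shrinking $G_{0}$, this proves (1), and $G_{0}$ is a lattice in the group of positive diagonal matrices of determinant one. So $\mathcal{C}$ contains every open orthant that it meets. As $\overline{\mathcal{C}}$ contains no line, we get (2).

Let $H_{k}$ be the Hermitian form of $-c_{\ell_{k}}$, and write $\ell_{I}=\sum a_{k}\ell_{k}$, where all $a_{k}>0$. The form $\sum a_{k}t_{k}H_{k}$ is positive definite for every $(t_{1},\dots,t_{d})\in G_{0}$. Letting one coordinate dominate, we find $H_{k}\geq0$. The polynomial $\det(\sum t_{k}H_{k})$ is nonzero and homogeneous of degree $g$. It is $G_{0}$-invariant, since $G_{0}$ preserves $\Lambda$. It is thus a multiple of $(t_{1}\cdots t_{d})^{e-1}$, where $g=d(e-1)$. Its degree in $t_{k}$ is the rank of $H_{k}$. Hence the injection $T_{0}A\rightarrow\bigoplus T_{0}A/\ker H_{k}$ is an isomorphism, which proves (3).
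\end{proof}

\section{Uniformization of the singularity}\label{uniformization}

We have now found the data of a cusp along the divisor $\hE$. To prove Theorem \ref{main}, we must extend them to a neighborhood. We first show that $\Omega$ extends to a form without zeros on $X^{o}$. This makes all obstructions vanish.

\subsection{The volume form has no zeros}

For an independent cell $J$ and a neighbor $j$ with $m_{j}\in W_{J}$, set $\varepsilon(J,j)=1$ if $j$ is higher and $\varepsilon(J,j)=-1$ otherwise. This does not depend on the adapted form. For a curve $C\subseteq E_{J}$, define
\[
\kappa(J,C)=\iota(J)\,(K_{Y}+E)\cdot C+\sum_{j}\varepsilon(J,j)\,\iota(J\cup j)\,E_{j}\cdot C,
\]
where the sum is over these neighbors.

\begin{lemma}\label{covers}
\begin{enumerate}
\item If $I$ is essential, then $\iota(I)=1$.
\item Let $J$ be an independent cell not contained in an essential cell. Assume that a component $C$ of a general fiber of $E_{J}\rightarrow\alpha(E_{J})$ is a curve, and that $m_{j}\in W_{J}$ for all neighbors with $E_{j}\cap C\neq\emptyset$. Then $\kappa(J,C)\leq0$.
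\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be a common multiple of all the indices $\iota$. As $\pi/kU_{\zz}$ is residually finite, there is a finite index normal subgroup $\pi'\leq\pi$ with $\pi'\cap U_{\zz}\subseteq kU_{\zz}$. Let $Y^{\natural}$ be the normalization of $Y$ in the corresponding cover. It is toroidal, and each of its cones is a copy of a cone of $Y$, with the lattice of integral points $v$ such that $m(v)\in\pi'$. A projective subdivision \cite{KKMS} gives a resolution $Y'$, with a weight $\varphi'$ as close as we like to the pull back of $\varphi$.

We use primes for the objects attached to $Y'$. The group $N'\leq N$ contains a multiple of every meridian and maps onto a finite index subgroup of $\Lambda$. Hence $U'=U$, and $A'\rightarrow A$ is an isogeny.

(1) The fibers of the covering $\hL'\rightarrow\hL\times_{A}A'$ are copies of $U_{\zz}/U'_{\zz}$. Take a general point of $A'$ and the point of $E_{I}$ with the same image in $A$. The preimage of the corresponding torus fiber of $\tau$ has
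\[
\Big[U_{\zz}:U'_{\zz}+\sum_{i\in I}\zz m_{i}\Big]=\iota(I)
\]
components. Fix a general $y\in\sigma_{I}$. These components give $\iota(I)$ distinct points over the chosen point of $A'$, each on the stratum of an essential cell of $\hD'$ whose cone contains $y$. By parts (1) and (3) of Proposition \ref{essential} applied to $Y'$, there is only one such point.

(2) Choose a cell $J'$ of $\hD'$ with $|J|$ vertices inside a cone over $J$. It is not contained in an essential cell. Otherwise the stratum of that cell would map into a stratum of $E_{J}$ which has at least $d$ independent meridians and dominates $A$, and this would be essential.

A component $C'$ of a general fiber of $\alpha'$ on $E_{J'}$ covers $C$, say with degree $\delta$. The covering is unramified outside the neighbors of $J$. At a point over $E_{j}\cap C$, its ramification index is the order of $m_{j}$ modulo $\sum_{i\in J}\zz m_{i}+(\pi'\cap U_{\zz})$. By the choice of $k$, this order is $k_{j}=\iota(J)/\iota(J\cup j)$.

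Such a point lies on a neighbor of $J'$ whose ray is in a cone over $J\cup j$ but not in its face over $J$. If $j$ is higher, then $\ell\circ m-\varphi$ is positive on this ray. So, for $\varphi'$ close enough to $\varphi$, this neighbor is higher as well. Let $B'$ be the reduced divisor of points of $C'$ over the higher neighbors of $J$. Proposition \ref{essential}(4) gives $H^{0}(C',K_{C'}+B')=0$. By the Riemann--Roch and Hurwitz formulas,
\[
0\geq\deg K_{C'}+2\deg B'=\delta\Big((K_{Y}+E)\cdot C+\sum_{j}\frac{\varepsilon(J,j)}{k_{j}}E_{j}\cdot C\Big)=\frac{\delta}{\iota(J)}\,\kappa(J,C).\qedhere
\]
\end{proof}

The group $G$ acts on the line $\cc\Omega$. Thus $\Omega$ descends to a section of $\omega_{E}\otimes\chi$, for a character $\chi$ of $G$.

\begin{proposition}\label{nozeros}
We have $\omega_{Y}(E)\otimes\chi\cong\oo_{Y}(Z)$ for an effective divisor $Z$ supported on $E$.
\end{proposition}

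\begin{proof}
By Lemma \ref{GR}, $\Omega$ extends to a section of $\omega_{Y}(E)\otimes\chi$. The sections of this line bundle generate it over $X^{o}$. So a general one is nonzero on $E$ and has a smooth zero divisor in $X^{o}$. Having logarithmic poles does not depend on the resolution, and neither does the statement. After further blow-ups over $x$, the divisor of our section is $R+Z$, where $Z=\sum b_{j}E_{j}\geq0$, $R$ is smooth, and $R+E$ has simple normal crossings. The section restricts to a nonzero multiple of the form $\Omega$ of the new resolution. Hence $b_{i}=0$ at all vertices of essential cells.

Suppose that $R$ meets $E$. We construct an effective $1$-cycle which has positive degree on $R$ and nonpositive degree on $K_{Y}+E-Z$. This is absurd, since the two divisors are numerically equivalent.

\emph{Construction of the cycle.} All meridians are nonzero, so Lemma \ref{existence} gives an independent cell $J_{0}$ such that $\alpha$ is generically finite on $R\cap E_{J_{0}}\neq\emptyset$. Then $p=|J_{0}|$ is $d-1$ or $d$. Put $W=W_{J_{0}}$, and choose $y\in\sigma_{J_{0}}$ outside all rational subspaces not containing $W$. Let $\mathcal{J}$ be the set of cells $J$ with $p$ vertices and $y\in\sigma_{J}$. Each of them is independent, spans $W$, and has $y$ in the relative interior of its cone. The set $\mathcal{J}$ is finite by Proposition \ref{cone}.

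Let $S\subseteq A$ be a general point if $p=d-1$, and a general complete intersection curve if $p=d$. For $J\in\mathcal{J}$, set $C_{J}=E_{J}\cap\alpha^{-1}(S)$. This is empty or a smooth curve, transverse to $R$ and to the neighbors of $J$. Since $C_{J_{0}}$ meets $R$, the cycle
\[
\Xi=\sum_{J\in\mathcal{J}}\iota(J)\,C_{J}
\]
satisfies $R\cdot\Xi>0$.

\emph{The local inequality.} We claim that $\kappa(J,C_{J})\leq0$ for all $J\in\mathcal{J}$. There are three cases.

First, assume that $J$ is not contained in an essential cell. Then $C_{J}$ is a union of general fibers of $E_{J}\rightarrow\alpha(E_{J})$. A neighbor $j$ meeting $C_{J}$ has $m_{j}\in W$, since otherwise $p=d-1$ and $J\cup j$ is essential. The claim follows from Lemma \ref{covers}(2).

Second, assume that $J$ is essential. By Proposition \ref{essential}(1), $\alpha|_{E_{J}}$ is an isomorphism near $C_{J}$, and no higher neighbor meets $C_{J}$. Thus $K_{E_{J}}\cdot C_{J}=0$. All indices involved equal one by Lemma \ref{covers}(1), so $\kappa(J,C_{J})=0$ by adjunction.

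Third, assume that $p=d-1$ and that $J$ lies in an essential cell. Then $E_{J}\rightarrow A$ has a rational section, so $C_{J}$ is connected. A neighbor which meets $C_{J}$ and whose meridian is not in $W$ forms an essential cell with $J$, and it meets $C_{J}$ once. We have $D_{\ell}\cdot C_{J}=0$ for a form $\ell$ defining $W$, so there are such neighbors on both sides of $W$. By Proposition \ref{essential}(3) there is exactly one on each side. Let $I$ and $I'$ be the resulting cells. By Proposition \ref{essential}(2), both neighbors are higher for the adapted form $\ell=(\ell_{I}+\ell_{I'})/2$. On the other hand, Lemma \ref{lifting} gives $h^{0}(C_{J},K_{C_{J}}+B_{J,\ell})\leq1$. Hence $C_{J}$ is rational and meets no other higher neighbor. Again all indices equal one, and $\kappa(J,C_{J})=0$.

\emph{Cancellation.} Consider the pairs $(J,j)$, where $J\in\mathcal{J}$ and $j$ is a neighbor with $m_{j}\in W$. Put $Q=J\cup j$. The expressions of $y$ as a nonnegative combination of the meridians of $Q$ form a segment, which is bounded since these meridians lie in $\mathcal{C}$. One endpoint has support $J$, and the other has support $J'=Q\setminus j'\in\mathcal{J}$ with $j'\neq j$. This defines an involution $(J,j)\mapsto(J',j')$, and
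\[
E_{j}\cdot C_{J}=\#(E_{Q}\cap\alpha^{-1}S)=E_{j'}\cdot C_{J'}.
\]
For a function $a$ on the vertices, let $\ell$ be a linear form with $\ell(m_{i})=a_{i}$ on $J$, and set
\[
\delta_{a}(J,j)=\iota(J)\,(a_{j}-\ell(m_{j})).
\]
Let $\sum_{q\in Q}n_{q}m_{q}=0$ be the primitive integral relation. Then $|n_{j}|=\iota(J)/\iota(Q)$, so that $\delta_{a}(J,j)=\mathrm{sign}(n_{j})\,\iota(Q)\sum n_{q}a_{q}$. The segment is parallel to $(n_{q})$, so $n_{j}$ and $n_{j'}$ have opposite signs. Therefore
\begin{equation}\label{antisymmetry}
\delta_{a}(J,j)=-\delta_{a}(J',j').
\end{equation}

Choose the weight so that the finitely many numbers $\delta_{\varphi}(J,j)$ are nonzero. Then $\varepsilon(J,j)=-\varepsilon(J',j')$ by \eqref{antisymmetry}, and we obtain
\[
(K_{Y}+E)\cdot\Xi=\sum_{J\in\mathcal{J}}\kappa(J,C_{J})\leq0.
\]
Moreover, $\iota(J)Z\cdot C_{J}=\sum_{j}\delta_{b}(J,j)E_{j}\cdot C_{J}$. In the first case above this holds because $D_{\ell}\cdot C_{J}=0$ for all $\ell$. In the other two it holds because $b$ vanishes on essential cells. By \eqref{antisymmetry}, $Z\cdot\Xi=0$. This is the desired contradiction.
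\end{proof}

\begin{lemma}\label{obstruction}
For $\mathbb{M}$ as in Lemma \ref{GR}, we have $H^{1}(Y,\oo_{Y}(-E)\otimes\mathbb{M})=0$.
\end{lemma}

\begin{proof}
The composition
\[
H^{1}(\oo_{Y}(-E)\otimes\mathbb{M})\rightarrow H^{1}(\oo_{Y}\otimes\mathbb{M})\rightarrow H^{1}(\oo_{Y}(Z)\otimes\mathbb{M})
\]
factors through $H^{1}(\oo_{Y}(Z-E)\otimes\mathbb{M})=H^{1}(\omega_{Y}\otimes\chi\otimes\mathbb{M})$, which is zero by Lemma \ref{GR}. The first arrow is injective, since the sections of $\oo_{E}\otimes\mathbb{M}$ are the invariant vectors and they extend to $Y$. The second is injective because $H^{0}(\oo_{Z}(Z)\otimes\mathbb{M})=0$. This last fact follows by induction on $Z$ from the sequence
\[
0\rightarrow\oo_{Z-E_{i}}(Z-E_{i})\rightarrow\oo_{Z}(Z)\rightarrow\oo_{E_{i}}(Z)\rightarrow0,
\]
with $E_{i}$ chosen as in \eqref{negativity}.
\end{proof}

\subsection{The map to the Siegel domain}

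\begin{proof}[Proof of Theorem \ref{main}]
The link of a cusp is homotopy equivalent to $\{\nu=1\}/\Gamma$, which is aspherical. The affine automorphisms of $\mathcal{S}$ permute the factors and their points at infinity. So they form a compact extension of a connected solvable Lie group, and the discrete group $\Gamma$ is virtually solvable.

Conversely, let $X_{0}$ be a singularity with aspherical link and virtually solvable local fundamental group $\Gamma$. Let $X\rightarrow X_{0}$ be the Galois cover given by Proposition \ref{nilpotent}, and choose a $\Gamma/\pi$-equivariant resolution $Y$. Then $N$ is normal in $\Gamma$, and $\overline{G}=\Gamma/N$ acts compatibly on $\hY$, $U$ and $A$. By Lemma \ref{obstruction}, every torsor under $\oo_{Y}(-E)\otimes\mathbb{M}$ has a section near $E$. If the torsor is $\Gamma/\pi$-equivariant, averaging gives an invariant section.

The local holomorphic extensions of $\alpha$ form such a torsor, with $\mathbb{M}=T_{0}A$. After shrinking $X$, we thus obtain a $\overline{G}$-equivariant extension $\alpha:\hY\rightarrow A$.

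Next, let $\mathbb{T}=U_{\zz}\otimes\cc^{*}$. The line bundles $\oo(D_{\ell})$, for $\ell$ integral, define a $\overline{G}$-equivariant $\mathbb{T}$-bundle $\mathcal{P}$ on $\hY$, with a canonical section over $\hX$. We have $H^{1}(\hE,\zz)=H^{1}(A,\zz)$. Since $\hD$ is simply connected, $H^{1}(\hE,\oo)$ is the space of compatible systems of antiholomorphic $1$-forms on the components, so it equals $H^{1}(A,\oo)$. Thus $\alpha^{*}$ is a bijection on topologically trivial line bundles. By Proposition \ref{structure}(1), there is a $\mathbb{T}$-bundle $\mathcal{Q}$ on $A$ with Chern classes $c_{\ell}$, unique up to isomorphism, such that $\mathcal{P}|_{\hE}\cong\alpha^{*}\mathcal{Q}|_{\hE}$.

Fix such an isomorphism. As holomorphic functions on $\hE$ are constant, there is a unique action of $\overline{G}$ on $\mathcal{Q}$ which makes it equivariant. Through the exponential map, its local extensions form a torsor as above, with $\mathbb{M}=U\otimes\cc$. So it extends equivariantly to $\hY$. Composing with the canonical section, we obtain a $\overline{G}$-equivariant holomorphic map
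\[
s:\hX\rightarrow\mathcal{Q}.
\]
The group $\pi_{1}(\mathcal{Q})$ is an extension of $\Lambda$ by $U_{\zz}$. The map $s_{*}:N\rightarrow\pi_{1}(\mathcal{Q})$ is the identity on $\Lambda$ and on the meridians, which generate $U_{\zz}$ by Lemma \ref{covers}(1). Hence it is an isomorphism.

Give the line bundles associated with $\mathcal{Q}$ compatible Hermitian metrics with translation invariant curvature. Minus the logarithms of the norms define a proper map $\eta:\mathcal{Q}\rightarrow U$, unique up to adding a constant. We can choose $\eta$ equivariant, because $H^{1}(\overline{G},U)=0$. Indeed, $\overline{G}$ is finite if $d=1$, and otherwise its finite index subgroup $G_{0}$ is Abelian and acts on $U$ through nontrivial characters. By Proposition \ref{cone}(3), after rescaling $\zeta$, the universal cover of $\mathcal{Q}$ has coordinates $(w,\zeta)$ in which
\[
\ell_{k}\circ\eta=\im w_{k}-|\zeta_{k}|^{2}.
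\]
So the universal cover of $\eta^{-1}(\mathcal{C})$ is $\mathcal{S}$.

Since $s_{*}$ is an isomorphism, the action of $\overline{G}$ lifts to an action of $\Gamma$ on $\mathcal{S}$. An element $\gamma$ acts affinely on $\zeta$ and sends $w$ to $\gamma w+\beta(\zeta)$, with $\beta$ holomorphic. The equivariance of $\eta$ shows that $\im\beta$ is affine, and so is $\beta$. The linear action preserves $\mathcal{C}$ and $U_{\zz}$, hence also $\nu$. By Proposition \ref{cone}, $\Gamma$ acts properly discontinuously, and cocompactly on the level sets of $\nu$. It acts freely because it is torsion free.

If $z_{j}$ are local equations of the components of $\hE$ through a given point, then near that point
\[
\eta\circ s=\sum_{j}(-\log|z_{j}|)\,m_{j}+O(1).
\]
All $m_{j}$ lie in the open cone $\mathcal{C}$, and $E$ is compact. Therefore, after shrinking, $s$ induces a holomorphic map $s_{0}:X_{0}^{o}\rightarrow\mathcal{S}/\Gamma$, and $\nu\circ s_{0}$ tends to infinity at the singular point.

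Restrict $s_{0}$ to a small closed conical neighborhood, and choose $t$ larger than the values of $\nu\circ s_{0}$ on its boundary. Then
\[
s_{0}:\{\nu\circ s_{0}>t\}\rightarrow\{\nu>t\}/\Gamma
\]
is proper. Its fibers are compact analytic subsets of a Stein space, so it is a finite branched covering. A regular level set of $\nu\circ s_{0}$ above $t$ is homologous to the link. Thus the degree of this covering is the degree of the induced map from the link to $\{\nu=1\}/\Gamma$. This is a map of aspherical manifolds inducing an isomorphism of fundamental groups, so the degree is one. Hence $s_{0}$ is a biholomorphism, and $X_{0}$ is a cusp of type $(d,e)$.
\end{proof}

\begin{remark}
Asphericity cannot be replaced by a condition on the fundamental group alone. By \cite{KK}, every polycyclic group is the local fundamental group of an isolated threefold singularity.
\end{remark}

\section{Applications}\label{applications}

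We end the paper with the proofs of the consequences stated in the introduction. We keep the notation of the proof of Theorem \ref{main}, and we start with the structure of the fundamental group.

\begin{proof}[Proof of Theorem \ref{groups}]
Take the preimage of $G_{0}$ in $\pi$. By Propositions \ref{structure}(1) and \ref{cone}(3), the Lie algebra of $N$ is $(\cc^{e-1})^{d}\oplus\rr^{d}$, and the $k$-th coordinate of the bracket is a nonzero multiple of the standard symplectic form in $\zeta_{k}$. This is a product of $d$ Heisenberg algebras of dimension $2e-1$, with center $U$. The action on the center is given by Proposition \ref{cone}(1).
\end{proof}

Next, we use the flat volume form of the Siegel domain to compute discrepancies.

\begin{proof}[Proof of Proposition \ref{lc}]
An element of $\Gamma$ multiplies the form $dw\wedge d\zeta$, up to sign, by the determinant of its action on $T_{0}A$. The automorphisms of a projective manifold act on its holomorphic volume forms through a finite group, see Theorem 14.10 in \cite{Uen}. So a power of $dw\wedge d\zeta$ descends to a nowhere vanishing pluricanonical form on $X_{0}^{o}$, and $X_{0}$ is $\qq$-Gorenstein.

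Locally on $\hY$, the form $s^{*}dw$ is a nonzero constant multiple of $\sum m_{j}\,dz_{j}/z_{j}$ plus a holomorphic form, while $s^{*}d\zeta$ is holomorphic. Hence $s^{*}(dw\wedge d\zeta)$ has logarithmic poles, and its residue along an essential stratum is nonzero. Thus $X$ is log canonical and not log terminal. The same holds for $X_{0}$ by Proposition 5.20 in \cite{KM}, since $X\rightarrow X_{0}$ is \'etale in codimension one.
\end{proof}

Finally, we identify the two extreme types.

\begin{proof}[Proof of Proposition \ref{prime}]
Either $d=1$ or $e=1$. If $d=1$, then $G$ is trivial, and $\mathcal{Q}$ is the complement of the zero section in a negative line bundle on $A$. The map $s$ identifies $X$ with the germ of the corresponding cone.

If $e=1$, the preimage of $G_{0}$ in $\pi$ is a group of affine maps of $U\otimes\cc$ with real coefficients and translation subgroup $U_{\zz}$. Choose an element of it with linear part $\gamma\neq1$, and take its fixed point as the origin. Taking commutators with this element shows that all translation parts lie in $(\gamma-1)^{-1}U_{\zz}$. So a finite index subgroup has the form $U_{\zz}\rtimes G_{1}$, where $G_{1}$ is a finite index group of totally positive units. The corresponding cover is a Hilbert modular cusp.
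\end{proof}

\end{document}
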